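# Non-Markovian dynamics of interacting open quantum systems at zero temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time dynamics of interacting fermionic open systems coupled to zero-temperature reservoirs with finite bands. Without interactions, such reservoirs support localized modes, which oscillate forever and store the initial state. We prove that interactions remove every localized mode they touch, provided the spectral density is bounded below near the Fermi level. The strengths of the interaction and of the coupling are arbitrary, as is the rest of the band structure. The Green function then has an absolutely continuous spectrum, and every state relaxes towards the ground states. For almost all system Hamiltonians, the reduced density matrix converges to a limit independent of the initial state.

---

Whether an open quantum system forgets its initial state is a basic question in the study of decoherence and transport. For quadratic Hamiltonians it was answered by Zhang, Lo, Xiong, Tu and Nori [1], who connected the exact master equation with the Green function

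$$
u(t)=\sum_j \mathcal Z_j e^{-i\omega_j t}+\int\frac{d\omega}{2\pi}\,\mathcal D(\omega)e^{-i\omega t}. \tag{1}
$$

The integral decays. The poles $\omega_j$ lie where the spectral density of the environment vanishes, and they give dissipationless oscillations (see also [2]). Reference [1] argues from the spectral representation of field theory that this structure persists with interactions. That representation, however, neither decides whether the weights $\mathcal Z_j$ remain nonzero nor excludes a singular continuous part.

Much less is known about interacting systems. Convergence to a steady state has been proved for weakly interacting fermions when the noninteracting problem has no bound states [3,4]. Bound states and strong interactions were listed as open problems even for a self-consistent mean-field model [5]. Relaxation to the ground state has been proved for atoms weakly coupled to bosonic fields, under a golden-rule condition [6]. The narrow-band Anderson model has been studied by numerical and approximate methods [7], and a recent perturbative treatment finds that weak anharmonicity gives a bosonic bound state a finite lifetime [8]. A general proof faces a clear obstacle. A mode far from the band can decay only by emitting many particle–hole pairs at once, and the amplitudes of all such processes might vanish.

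Here we show that they cannot all vanish. If they did, causality would force all long nested commutators of the system operators to be incapable of lowering the energy. For a quadratic Hamiltonian this is no restriction, because those commutators are zero. For an interacting Hamiltonian they generate every observable, so the state must already be a ground state.

*Interacting open systems and Green functions.—* We consider $N$ fermionic orbitals coupled to free reservoirs by particle exchange,

$$
H=H_S+H_B+\sum_{i=1}^N\big(a_i^\dagger b(g_i)+b^\dagger(g_i)a_i\big). \tag{2}
$$

Here $H_S$ is any Hermitian, number-conserving polynomial in $a_i,a_i^\dagger$. The operator $H_B$ is the second quantization of a bounded one-particle Hamiltonian $h_B$, which includes all reservoirs. For $\varphi\in\mathbb C^N$ we write $a^\dagger(\varphi)=\sum_i\varphi_ia_i^\dagger$ and $G\varphi=\sum_i\varphi_ig_i$. Reservoir modes orthogonal to all $h_B^ng_i$ are decoupled, and we discard them. The spectral density $J_{ij}(\omega)$ is $2\pi$ times the absolutely continuous density of $\langle g_i,\delta(\omega-h_B)g_j\rangle$.

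The reservoirs have zero temperature and a common Fermi level $\omega=0$. Thus $H$ acts on the Fock space $\mathcal H$ of the system and of the particles and holes in the Fermi sea. It is bounded below, and $E_0$ denotes the bottom of its spectrum. An initial state is any density matrix on $\mathcal H$, so initial correlations are allowed.

Let $\mathfrak A$ be the norm-closed algebra generated by all fermion operators, and $\mathfrak A_S$ its system part. We write $A(t)=e^{itH}Ae^{-itH}$, and $\tau_B^t$ for the evolution under $H_B$ alone. The bracket $[A,B]$ is the anticommutator if $A$ and $B$ are both odd, and the commutator otherwise. The equations of motion are

$$
\dot a^\dagger(\varphi)=i[H_S,a^\dagger(\varphi)]+ib^\dagger(G\varphi),\qquad
\dot b^\dagger(f)=ib^\dagger(h_Bf)+ia^\dagger(G^*f). \tag{3}
$$

The reduced density matrix is defined by $\mathrm{tr}\,\rho(t)X=\langle X(t)\rangle$ for $X\in\mathfrak A_S$. As in [1], the Green function is $u_{ij}(t,t_0)=\langle[a_i(t),a_j^\dagger(t_0)]\rangle$.

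For an open set $O\subset\mathbb R$, let $\mathcal S(O)$ consist of the functions $\chi(t)=\int\kappa(\omega)e^{-i\omega t}d\omega$ with $\kappa\in C_c^\infty(O)$, and put

$$
A_\chi=\int\chi(t)A(t)\,dt .
$$

The spectrum $\mathrm{Sp}\,A$ is the smallest closed set such that $A_\chi=0$ whenever $\kappa$ is supported outside it. We use its standard properties [9, Sec. 3.2.3]. The operator $A$ changes the energy only by amounts in $\mathrm{Sp}\,A$, and compact spectra add under products. Also $\mathrm{Sp}\,A_\chi\subset\operatorname{supp}\kappa$, and $A_\chi=A$ if $2\pi\kappa=1$ near $\mathrm{Sp}\,A$.

Because of the orthogonality catastrophe [10], $\mathcal H$ need not contain a vector of lowest energy. We therefore use the infinite-volume definition. A *ground state* is a state $\Omega$ on $\mathfrak A$ with $-i\Omega(A^\dagger\dot A)\ge0$ for all differentiable $A$. Equivalently [9, Prop. 5.3.19],

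$$
\Omega\big((A_\chi)^\dagger A_\chi\big)=0\qquad\text{for all }A\in\mathfrak A,\ \chi\in\mathcal S((-\infty,0)). \tag{4}
$$

A ground state is stationary, and its excitation Hamiltonian (the generator in its GNS representation) is nonnegative.

*General zero-temperature dynamics.—* We make two assumptions.

**(A1)** The environment is metallic: for some $c,w>0$, the matrix inequality $J(\omega)\ge c$ holds for almost all $|\omega|<w$.

**(A2)** No orbital is free: for every $\varphi\neq0$, the commutator $[a(\varphi),H_S]$ is nonlinear in the fermion operators.

The window $w$ may be arbitrarily small. Outside it the environment may have gaps, singular band edges and discrete levels. Condition (A2) is open, and it holds, for instance, for a charging energy $U(\sum_ia_i^\dagger a_i)^2$ with $U\ne0$ and $N\ge2$. Systems with free orbitals are reduced to this case in the discussion.

**Theorem.** *Assume (A1) and (A2).*

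*(i) The spectrum of $H$ is purely absolutely continuous, apart from a possible eigenvalue at $E_0$. The same holds for the excitation Hamiltonian of every ground state.*

*(ii) For every initial state, each weak-$*$ limit point of the evolving state as $t\to\infty$ is a ground state, and $d\rho/dt\to0$.*

*(iii) For every initial state, $u(t,t_0)\to0$ as $t\to\infty$. In every ground state, $u$ has the form (1) with $\mathcal D$ integrable and no poles.*

*(iv) Let $K\in\mathfrak A_S$ be Hermitian and number conserving. Among the Hamiltonians $H_S+\lambda K$ obeying (A2), all but countably many make $\mathrm{tr}\,\rho(t)K$ converge to a limit independent of the initial state. For Lebesgue-almost every $H_S$ obeying (A2), the whole matrix $\rho(t)$ converges, with the same limit for all initial states that commute with the particle number.*

The proof starts from the incoming and outgoing fields of the reservoirs.

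*Asymptotic fields.—* Asymptotic fields are a standard tool, used for impurity models by Hepp [11]. We need only those of low energy.

Call $x=a^\dagger(\varphi)$ or $x=a(\varphi)$ an *orbital operator*. For $x=a^\dagger(\varphi)$ and $k(t)=\int\kappa(\omega)e^{-i\omega t}d\omega$ in $\mathcal S((-w,w))$, set

$$
y=b^\dagger(f),\qquad f=\sum_j\psi_j(h_B)P_{\rm ac}\,g_j,\qquad \psi(\omega)=-2\pi i\,\kappa(\omega)J(\omega)^{-1}\varphi ,
$$

where $P_{\rm ac}$ projects on the absolutely continuous subspace of $h_B$. Then $iG^*e^{-ith_B}f=k(t)\varphi$. By (A1), the spectral measure of $f$ has a density bounded by $2\pi|\kappa|^2|\varphi|^2/c$. For $x=a(\varphi)$, take the adjoint of this construction with $\bar k$ in place of $k$.

In both cases Eq. (3) shows that $Y_t=e^{itH}\tau_B^{-t}(y)e^{-itH}$ obeys $dY_t/dt=k(t)x(t)$. The norm limits $y_\pm=\lim_{t\to\pm\infty}Y_t$ therefore exist, and

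$$
y_+-y_-=x_k,\qquad \|x_k\|\le 2c^{-1/2}|\varphi|\,\|k\|_{L^2}. \tag{5}
$$

Since $[Y_t,X(t)]=0$ for $X\in\mathfrak A_S$, we also have

$$
-[y_-,X(t)]=\int_{-\infty}^tk(s)\,[x(s),X(t)]\,ds. \tag{6}
$$

The maps $y\mapsto y_\pm$ preserve anticommutators and satisfy $y_\pm(t)=(\tau_B^ty)_\pm$. Hence $\mathrm{Sp}\,y_\pm\subset\operatorname{supp}\kappa$. When $k\in\mathcal S((-w,0))$, we call $y_\pm$ *soft annihilators*. They remove an incoming or outgoing particle or hole.

The first lemma says that a state of finite energy contains only finitely many such quanta. It is a simple form of Buchholz's bound on energy-lowering operators [12].

**Lemma 1.** *In any representation in which the dynamics has a Hamiltonian $H$ bounded below, every soft annihilator satisfies $y_\pm e^{-itH}\to0$ strongly as $t\to\infty$. Moreover $y_\pm P_{\rm s}=0$, where $P_{\rm s}$ projects on the singular subspace of $H$, including its eigenvectors.*

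*Proof.* Let $\operatorname{supp}\kappa\subset(-w,-\eta]$ with $\eta>0$. Let $\Psi$ have energy at most $M\eta$ above the bottom of the spectrum, with $M$ an integer. Give the span $V$ of the operators $\tau_B^ty$ the inner product defined by $[z^\dagger,z']$.

For orthonormal $z^1,\dots,z^r\in V$, the operators $z^j_\pm$ obey the canonical anticommutation relations. Each lowers the energy by at least $\eta$, so any product of $M+1$ of them annihilates $\Psi$. The associated number operator is therefore at most $M$ on $\Psi$:

$$
\sum_j\|z^j_\pm\Psi\|^2\le M\|\Psi\|^2 .
$$

Thus $z\mapsto z_\pm\Psi$ is a Hilbert–Schmidt map. The completion of $V$ is a space $L^2(m(\omega)d\omega)$ with bounded $m$, in which $\tau_B^ty$ is the function $e^{i\omega t}$. Plancherel's theorem gives

$$
\int\|y_\pm e^{-itH}\Psi\|^2dt\le2\pi\|m\|_\infty M\|\Psi\|^2 .
$$

The integrand is uniformly continuous, so it tends to zero. If $\Psi$ lies in the singular subspace, then $\langle\Phi,y_\pm e^{-itH}\Psi\rangle$ is a square-integrable Fourier transform of a singular measure, and hence vanishes for every $\Phi$. Both claims follow, because vectors of bounded energy are dense in the whole space and in the singular subspace. ∎

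*From soft quanta to all energies.—* The central step extends Lemma 1 to every operator that lowers the energy, by however much.

**Proposition.** *Assume (A1) and (A2). Let $\mathcal J\subset\mathfrak A$ be a closed left ideal that is invariant under time evolution and contains all soft annihilators. Then $A_\chi\in\mathcal J$ for all $A\in\mathfrak A$ and $\chi\in\mathcal S((-\infty,0))$.*

We prove it in three steps. The first uses the retarded products of Lehmann, Symanzik and Zimmermann [13] and an analyticity argument of Reeh–Schlieder type [14].

**Lemma 2.** *Let $x_0,\dots,x_n$ be orbital operators, let $s_0,\dots,s_n$ be real, and put*

$$
C=[x_n(s_n),\dots,[x_1(s_1),x_0(s_0)]\dots]. \tag{7}
$$

*Then $C_\chi\in\mathcal J$ for all $\chi\in\mathcal S((-(n+1)w,0))$.*

*Proof.* Choose $k_j\in\mathcal S((-w,0))$. Let $y_{j\pm}$ be the soft annihilators belonging to $(x_j,k_j)$, and put $D_j=-[y_{j-},\,\cdot\,]$. Equations (5) and (6) give

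$$
D_n\cdots D_1(y_{0+}-y_{0-})=\int R(s_0,\dots,s_n)\prod_{j=0}^nk_j(s_j)\,ds_j. \tag{8}
$$

The kernel $R$ vanishes if some $s_j>s_0$. Otherwise it is, up to the sign of the permutation, the nested commutator of the $x_j(s_j)$ with times decreasing from the inside outwards.

This follows by induction. By Eq. (6), the contribution to $D_j$ from time $s$ acts only on the entries later than $s$, and it acts on them as the derivation $[x_j(s),\cdot\,]$. Those entries form an inner bracket. So $x_j(s)$ is inserted at its time-ordered place, with one minus sign for each outer entry it passes.

The left side of Eq. (8) is a sum of products ending in a soft annihilator, so it lies in $\mathcal J$. Let $\ell$ be a bounded linear functional vanishing on $\mathcal J$. Products of test functions span a dense set, so the Fourier transform of the bounded function $\ell(R)$ vanishes on the cube $(-w,0)^{n+1}$.

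Fix $\nu\in(-(n+1)w,0)$ and put $\omega_*=\nu/(n+1)$. Take $\chi$ with frequencies in a small interval around $\nu$, and $\chi_1,\dots,\chi_n$ with frequencies in a small interval around $-\omega_*$. The test function $\chi(s_0)\prod_{j\ge1}\chi_j(s_0-s_j)$ has all its frequencies near $(\omega_*,\dots,\omega_*)$, inside the cube. Time-translation covariance of $R$ then gives

$$
\int F(r)\prod_{j=1}^n\chi_j(r_j)\,dr_j=0,\qquad F(r)=\ell\big(R(0,-r_1,\dots,-r_n)_\chi\big). \tag{9}
$$

The function $F$ is bounded and vanishes unless all $r_j\ge0$.

Now a bounded function $F_1$ supported on a half-line vanishes almost everywhere if its Fourier transform vanishes on an interval. To see this, multiply it by a nonzero $\zeta\in\mathcal S((-\epsilon,\epsilon))$ with $\epsilon$ small. The Fourier transform of the integrable function $F_1\zeta$ is holomorphic in a half-plane, continuous up to the real axis, and zero on an interval. By Schwarz reflection it is identically zero. Since $\zeta$ is entire, $F_1=0$ almost everywhere.

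Applying this fact to one variable of Eq. (9) at a time gives $F=0$ almost everywhere. In particular, $\ell(C_\chi)=0$ for almost all $s_n<\dots<s_1<s_0=0$.

The restriction on the times can be dropped. Indeed $x(t)=\Gamma_tx\Gamma_t^{-1}$, where $\dot\Gamma_t=i\Gamma_t\tau_B^t(H-H_B)$ and $\Gamma_0=1$. The coefficient of this linear equation is entire in $t$ because $h_B$ is bounded. So $x(t)$ is entire, and $\ell(C_\chi)$ vanishes for all $s_1,\dots,s_n$.

The Hahn–Banach theorem now gives $C_\chi\in\mathcal J$. Invariance of $\mathcal J$ removes the condition $s_0=0$, and a partition of unity in $\nu$ gives all the stated $\chi$. ∎

Let $\mathfrak g_n$ be the closed span of the commutators (7) with at least $n$ entries, where a single $x(s)$ counts as one entry. Put

$$
\mathfrak f=\bigcap_{n\ge1}\mathfrak g_n .
$$

The Jacobi identity gives $[\mathfrak g_m,\mathfrak g_n]\subset\mathfrak g_{m+n}$, and hence $[\mathfrak g_1,\mathfrak f]\subset\mathfrak f$. All these spaces are invariant under time evolution, adjoints, and the gauge transformations $(a,b)\mapsto e^{i\theta}(a,b)$. Any given $\chi\in\mathcal S((-\infty,0))$ is covered by Lemma 2 for all large $n$. Therefore

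$$
X_\chi\in\mathcal J\qquad\text{for all }X\in\mathfrak f,\ \chi\in\mathcal S((-\infty,0)). \tag{10}
$$

For a quadratic Hamiltonian, $\mathfrak f=\{0\}$. The second step shows that (A2) leads to the opposite extreme.

**Lemma 3.** *The closed algebra $\mathfrak B$ generated by $1$ and $\mathfrak f$ equals $\mathfrak A$.*

*Proof.* The algebra $\mathfrak B$ inherits the invariances of $\mathfrak f$. It is also invariant under $[z,\cdot\,]$ for $z\in\mathfrak g_1$.

Let $W=\{\varphi:a^\dagger(\varphi)\in\mathfrak B\}$. Choose Majorana operators $\gamma_1,\dots,\gamma_{2N}$, with $[\gamma_j,\gamma_l]=2\delta_{jl}$, adapted to $W\oplus W^\perp$. Call them *inner* and *outer*, respectively. By invariance under gauge transformations and adjoints, every linear form in the $\gamma_j$ that lies in $\mathfrak B$ is inner. The map $\partial_j=\frac12[\gamma_j,\cdot\,]$ preserves $\mathfrak B$. It deletes $\gamma_j$ from a monomial, up to a sign, and annihilates monomials without $\gamma_j$.

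(a) *Every element of $\mathfrak B\cap\mathfrak A_S$ is a polynomial in inner operators.* Suppose some element is not. Among its monomials containing an outer factor, pick one of highest degree. Apply the $\partial_j$ that delete all its factors except one outer factor. The result is an inner polynomial plus a nonzero outer linear form. That form then lies in $\mathfrak B$, a contradiction.

(b) *No monomial of $H_S$ of degree at least four has both inner and outer factors.* We have $\dot\gamma_j\in\mathfrak g_1$, and Eq. (3) gives

$$
[\gamma_l,\dot\gamma_j]=-4i\,\partial_l\partial_jH_S. \tag{11}
$$

If $\gamma_l$ is inner, this operator lies in $\mathfrak B$, so it is an inner polynomial by (a). A mixed monomial of degree at least four would violate this: delete an inner factor $\gamma_l$ and one further factor $\gamma_j$, keeping an outer one.

(c) *No monomial of $H_S$ of degree at least four is purely outer.* Otherwise take such a monomial of highest degree $d$. Apply to $H_S$ the $\partial_j$ for $d-2$ of its factors, and call the result $q$. Since $d-2\ge2$, Eq. (11) gives $q\in\mathfrak g_1$. By (b), $q$ is a constant plus a nonzero quadratic form in outer operators. Its quadratic coefficients are real up to a common phase, because $H_S$ is Hermitian.

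Thus $[q,\cdot\,]$ acts on outer linear forms as a multiple of a nonzero real antisymmetric matrix. It has an eigenvector $x$ with eigenvalue $\lambda\neq0$. Applying $[q,\cdot\,]$ $n$ times gives

$$
x=\lambda^{-n}[q,\dots,[q,x]\dots]\in\mathfrak g_n
$$

for every $n$. So $x\in\mathfrak f$, a contradiction.

By (b) and (c), $[a(\varphi),H_S]$ is linear for every $\varphi\perp W$. Condition (A2) forces $W=\mathbb C^N$, so $\mathfrak A_S\subset\mathfrak B$. Finally, $\mathfrak B$ contains the time derivatives of its differentiable elements. Equation (3) then gives $b^\dagger(h_B^nG\varphi)\in\mathfrak B$ for all $n$ and $\varphi$. Hence $\mathfrak B=\mathfrak A$. ∎

The third step is the reordering argument familiar from lowest-weight representations.

*Proof of the Proposition.* By Lemma 3 it suffices to treat $A=X_1\cdots X_m$, with each $X_j\in\mathfrak f$ even or odd. We use induction on $m$. For $m=0$ we have $1_\chi=0$.

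For $m\ge1$, let $\chi$ have frequencies below $-\eta<0$. Each $X_j$ is a norm limit of finite sums of filtered elements of $\mathfrak f$ whose spectra have diameter less than $\eta/m$. We may therefore assume that each $X_j$ has such a spectrum.

If $A_\chi\ne0$, the sum of these spectra contains a point below $-\eta$. Some $\mathrm{Sp}\,X_j$ then contains a point below $-\eta/m$, and so lies entirely in $(-\infty,0)$. This $X_j$ is unchanged by a suitable negative-frequency filter, so $X_j\in\mathcal J$ by Eq. (10).

Commute $X_j$ to the right end of the product. The reordered product lies in $\mathcal J$, and so does its filtered version. Each correction term is a product of $m-1$ elements of $\mathfrak f$, to which the induction hypothesis applies. ∎

*Spectrum and relaxation.—* We now apply the Proposition to the two ideals supplied by Lemma 1.

*Proof of (i).* Take $\mathcal J=\{A:AP_{\rm s}=0\}$. Let $\Psi$ be a singular vector with energies in $[E_0+2\eta,E_1]$, where $\eta>0$. Choose a cyclic vector $\Phi$ with energies in $[E_0,E_0+\eta]$. In the irreducible representation on $\mathcal H$, every nonzero vector is cyclic. In the representation of a ground state, take its GNS vector, with $E_0=0$.

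Choose $\chi\in\mathcal S((-\infty,0))$ with $2\pi\kappa=1$ near $[E_0-E_1,-\eta]$. Then

$$
\langle\Phi,A\Psi\rangle=\langle\Phi,A_\chi\Psi\rangle=0
$$

for all $A\in\mathfrak A$. Hence $\Psi=0$. ∎

*Proof of (ii).* Take $\mathcal J=\{A:Ae^{-itH}\to0\text{ strongly}\}$. The Proposition shows that every limit point $\Omega$ satisfies Eq. (4), so it is a ground state. Stationarity gives $\Omega(\dot X)=0$ for $X\in\mathfrak A_S$. The set of states is weak-$*$ compact, so $d\,\mathrm{tr}\,\rho(t)X/dt=\langle\dot X(t)\rangle\to0$. ∎

*Proof of (iii).* Let $x$ be an orbital operator. Choose $k\in\mathcal S((-w,w))$ with $\int k=1$, and put $k_T(t)=k(t/T)/T$ for $T\ge1$. For a stationary state $\Omega$, Eq. (5) gives

$$
\Omega(x)=\Omega(x_{k_T})=O(T^{-1/2}),
$$

so $\Omega(x)=0$. By (ii), $\langle\Psi,x(t)\Psi\rangle\to0$ for every vector $\Psi$. By polarization $x(t)\to0$ weakly, and therefore $u(t,t_0)\to0$.

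The same argument applies in the representation of a ground state. There $u$ is a sum of Fourier transforms of spectral measures of the excitation Hamiltonian. By (i), these are absolutely continuous except possibly for an atom at zero. Since $u\to0$, their sum has no such atom. ∎

For (iv) we must compare different ground states. We do this by applying a Lieb–Schultz–Mattis twist [15] to two copies of the model.

**Lemma 4.** *Let $K\in\mathfrak A_S$ be Hermitian and number conserving. If $\Omega$ and $\Omega'$ are ground states for $H_S$ and $H_S+K$, respectively, then $\Omega'(K)\le\Omega(K)$.*

*Proof.* Averaging over gauge transformations, we may take both states to be even. Their product is then a ground state of two uncoupled copies with system Hamiltonians $H_S$ and $H_S+K$.

Decompose the one-particle space as $\bigoplus_{n\ge0}\mathfrak h_n$. Here $\mathfrak h_0=\mathbb C^N$, and $\mathfrak h_1\oplus\dots\oplus\mathfrak h_n$ is spanned by the $h_B^mg_i$ with $m<n$. Each block has dimension at most $N$. The one-particle operator $h'=h_B+G+G^*$, which generates $H-H_S$, connects only equal or neighboring blocks.

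For a positive integer $L$, let $\mathcal U_\pm$ be the unitary that rotates the two copies of $\mathfrak h_n$ into each other by the angle $\pm\frac\pi2\max(1-n/L,0)$. It involves finitely many modes, so it is a differentiable element of the doubled algebra. By the ground-state inequality, the energy change it produces is nonnegative.

Both rotations exchange the two systems, which contributes $\Omega(K)-\Omega'(K)$ to this change. They leave the diagonal blocks of $h'$ unchanged. Each of the first $L$ hopping blocks is multiplied by a rotation through $\pm\pi/2L$, whose average over the two signs is $\cos(\pi/2L)$. The averaged change of $h'\oplus h'$ therefore has trace norm at most $4NL\|h'\|(1-\cos(\pi/2L))$, and this bounds the norm of its second quantization. Hence $\Omega(K)-\Omega'(K)\ge-O(1/L)$. Let $L\to\infty$. ∎

*Proof of (iv).* Let $I(\lambda)$ be the interval of values of $K$ in the ground states for $H_S+\lambda K$. Lemma 4 gives $\max I(\lambda')\le\min I(\lambda)$ for $\lambda'>\lambda$. These intervals have disjoint interiors, so all but countably many are single points. Together with (ii), this proves the first assertion.

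The set of $H_S$ for which this interval has length at least $1/m$ is closed, by weak-$*$ compactness and continuity of the ground-state inequality in $H_S$. It meets every line parallel to $K$ in a countable set, so it is null by Fubini's theorem. Now let $m$ run over the positive integers and $K$ over a basis. For almost every $H_S$, all ground states agree on all number-conserving system operators. If the initial state commutes with the particle number, these expectations determine $\rho(t)$, and (ii) gives convergence. ∎

*Examples and discussion.—* The first example is the single-electron transistor of Ref. [1], now with spin and Coulomb repulsion:

$$
H_S=\varepsilon(n_\uparrow+n_\downarrow)+Un_\uparrow n_\downarrow .
$$

The spectral density is a Lorentzian with a sharp cutoff, and we place the Fermi level inside the band. At $U=0$ there are two localized modes per spin, one on each side of the band [1]. For every $U\neq0$, the Theorem shows that both poles are absent. The occupation converges for all but countably many $\varepsilon$, and at fixed $\varepsilon$ the double occupancy converges for all but countably many $U$.

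For this model Lemma 3 rests on two identities,

$$
[\dot a_\uparrow,a_\uparrow^\dagger]=-i(\varepsilon+Un_\downarrow),\qquad[n_\downarrow,a_\downarrow]=-a_\downarrow. \tag{12}
$$

They express $a_\downarrow$ through arbitrarily long commutators precisely when $U\ne0$. The limits $U\to0$ and $t\to\infty$ do not commute: by Duhamel's formula $u$ differs from its free value by at most $4|U||t-t_0|$, so the oscillations persist for times of order $1/|U|$. A classical counterpart is the global attraction proved by Komech and Komech [16], where a nonlinearity also spreads gap frequencies into the continuum.

The second example has leads attached to only some of the orbitals. Consider a finite Hubbard chain with nonzero real hoppings $t_m$ and nonzero on-site interactions $U_m$. Attach separate spin-independent leads to its ends, and assume (A1) only for the first site. Lemmas 1 and 2 apply to the orbital operators of that site. Define $\mathfrak f$ and $\mathfrak B$ using these alone. Equation (12), with either choice of spins, puts the first site in $\mathfrak B$.

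Suppose sites $1,\dots,m$ lie in $\mathfrak B$ and $m$ is not the last site. By the equation of motion, $\mathfrak B$ contains $x_\sigma=t_ma_{m+1,\sigma}$, plus a lead operator if $m=1$. Then $[\dot x_\uparrow,x_\uparrow^\dagger]$ equals $-it_m^2U_{m+1}n_{m+1,\downarrow}$ up to a constant, and

$$
[n_{m+1,\downarrow},x_\downarrow]=-t_ma_{m+1,\downarrow}.
$$

The same holds with the spins exchanged, so site $m+1$ lies in $\mathfrak B$. Thus $\mathfrak B=\mathfrak A$. Parts (i) and (ii) hold for this chain, and (iii) holds at the first site. In particular, no doubly occupied excited state is stable, however large the $U_m$ are compared with the bandwidth.

The third example is a system that obeys (A1) but violates (A2). Let $W$ be the orthogonal complement of those $\varphi$ for which $[a(\varphi),H_S]$ is linear. Then $H_S$ is a quadratic operator plus a polynomial in the orbitals of $W$. We may count the other orbitals as part of the reservoir, after which (A2) holds if $W\neq\{0\}$. Condition (A1) is preserved, because the new inverse one-particle Green function is a Schur complement of the old one and inherits the lower bound on its imaginary part.

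The total system now splits into an interacting part and the discarded free modes. The proofs of (ii) and (iii) apply to the former, since they need only a Hamiltonian bounded below. The latter evolve with the quadratic Hamiltonian. Hence a localized mode survives exactly when its wave function vanishes on $W$.

Some condition like (A1) is also necessary. If the Fermi level lies below the band and the transistor is initially empty, $u$ is a one-particle amplitude. It is then independent of $U$, and both poles remain.

*Conclusion.—* We have decided which dissipationless modes of Ref. [1] survive interactions in a metallic environment at zero temperature: only those that vanish on the interacting orbitals. When every orbital interacts, the pole part of Eq. (1) is absent and no singular continuous part replaces it. The system relaxes towards its ground states at any coupling strength, and for almost all parameters it loses all memory of its initial state. The argument gives no relaxation rate. It also leaves open whether $\rho(t)$ converges at the exceptional parameters, where ground states with different reduced density matrices coexist.
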